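\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sw}{{\mathcal S}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\begin{document}
\title{A Fourier interpolation formula related to the Harper equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the values taken by a Schwartz function and by its Fourier
transform at the points $\pm((m+\frac12)\alpha+(n+\frac12)\beta)$,
$m,n\ge0$, where $\alpha\beta=\frac12$. We prove that these values
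determine the function and can be prescribed freely if and only if
$\alpha/\beta$ is irrational and its partial quotients have bounded
arithmetic means. This gives uncountably many non-redundant formulas of
the Radchenko--Viazovska type whose nodes are not perturbations of the
square roots of integers. In place of modular forms, the proof uses two
commuting Harper operators.
\end{abstract}
\maketitle

\section{Introduction}
We consider the map
\begin{equation}\label{eq:map}
f\mapsto\big(f|_\Lambda,\ \hat f|_\Lambda\big),\qquad
\hat f(\xi)=\int_\R f(x)e^{-2\pi ix\xi}\,dx,
\end{equation}
where $f$ belongs to the Schwartz space $\Sw=\Sw(\R)$, and
$\Lambda\subset\R$ is a discrete set. Let $s(\Lambda)$ be the Fr\'echet
space of the functions on $\Lambda$ that decay faster than any power of
$|\lambda|$. We call $\Lambda$ a {\it free interpolation set}
if~\eqref{eq:map} is an isomorphism of $\Sw$ onto $s(\Lambda)^2$.

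Radchenko and Viazovska~\cite{RV} discovered that, up to a
finite-dimensional correction, the set $\{\pm\sqrt n\}$ has this property.
Their proof rests on modular forms, and its algebraic mechanism breaks down
when the squares of the nodes are not integers, see the discussion
in~\cite{Co}. To our knowledge, the non-redundant formulas on $\Sw$ found
since then are derived from theirs by perturbing the nodes~\cite{RS,CR}.
The formula of~\cite{Ze}, where sparse blocks of nodes are replaced, is
also derived from it. The formulas of~\cite{BRS} concern functions analytic
in a strip. The method of~\cite{KNS} needs no arithmetic, but it gives
formulas for supercritical sets, where the samples satisfy infinitely many
relations. For what is known at the critical density,
see~\cite{Ku,Ly,BBRSS}. It has remained open whether there are free
interpolation sets of a different nature than the square roots.

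Here we construct such sets. They form part of a one-parameter family, and
we determine exactly which members of the family are free interpolation
sets. Let $0<\alpha\le\beta$ and $\alpha\beta=\frac12$. Put
\begin{equation}\label{eq:nodes}
\Lambda=\{\pm\lambda_{mn}:\ m,n=0,1,2,\dots\},\qquad
\lambda_{mn}=(m+\tfrac12)\,\alpha+(n+\tfrac12)\,\beta,
\end{equation}
and $\omega=\alpha/\beta$. If $\omega$ is irrational, we denote its partial
quotients by $a_1,a_2,\dots$.
\begin{Th}\label{th:main}
The set~\eqref{eq:nodes} is a free interpolation set if and only if
$\omega$ is irrational and
\begin{equation}\label{eq:cond}
\sup_{n\ge1}\frac{a_1+\dots+a_n}{n}<\infty.
\end{equation}
In this case, for each $\lambda\in\Lambda$, there is a unique
$u_\lambda\in\Sw$ such that $u_\lambda(\mu)=\delta_{\lambda\mu}$ and
$\hat u_\lambda(\mu)=0$ for all $\mu\in\Lambda$. For all $f\in\Sw$,
\begin{equation}\label{eq:formula}
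f(x)=\sum_{\lambda\in\Lambda}f(\lambda)\,u_\lambda(x)
+\sum_{\lambda\in\Lambda}\hat f(\lambda)\,\hat u_\lambda(-x),
\end{equation}
the series converging in $\Sw$.
\end{Th}
Condition~\eqref{eq:cond} holds for all badly approximable numbers, and in
particular for quadratic irrationals. For example, $\omega=2-\sqrt3$ gives
the free interpolation set
$$\big\{\,(k\sqrt3+l)/2\ :\ k,l\in\Z,\ \ |l|<|k|,\ \ k+l\ \text{odd}\,\big\}.$$

The number of nodes in $[0,T]$ is asymptotic to $T^2$, as for the square
roots. This is the critical density of~\cite{Ku}. However, the remainder in
this asymptotics is unbounded~\cite{HL}, so the $j$-th positive node is not
of the form $\sqrt{j+O(1)}$. The set $\Lambda$ lies in a group of rank two.
It is a cut-and-project set with a linearly growing window; growing windows
were used in~\cite{LO} to construct crystalline measures. Away from the
critical density, Fourier uniqueness is known to depend mainly on the
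spacing of the nodes~\cite{KNS,Ad}. Theorem~\ref{th:main} shows that, at
this density, free interpolation can be decided by a Diophantine condition.

The proof starts from the observation that the functionals
in~\eqref{eq:map} are linked by three-term relations generated by two
commuting operators, the Harper operator and its modular dual in the sense
of Faddeev~\cite{Fa}. This leads to four explicit common solutions of two
Harper equations. In Section~\ref{sec:two}, we describe them and state two
theorems: the solutions are tempered, and they span all the common
solutions. In Section~\ref{sec:proof}, we deduce Theorem~\ref{th:main}.

The two theorems are proved in Section~\ref{sec:last} with the tools
prepared in Section~\ref{sec:mono}. There we use the monodromization method
of Buslaev and Fedotov~\cite{BF}, who constructed minimal entire solutions
and showed that their monodromy matrices are trigonometric polynomials.
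From Fedotov and Sandomirskiy~\cite{FS}, we take the renormalization
formula for cocycles and the Wronskian argument that produces a second
scalar equation for a minimal solution. To these we have to add estimates
that are uniform in the frequency.

\section{Common solutions of two Harper equations}\label{sec:two}
In this section, we rewrite~\eqref{eq:map} in a form adapted to the Harper
operator and introduce the canonical solutions. Unless stated otherwise,
$\omega\in(0,1)$ is irrational. Note that $\omega=2\alpha^2$ and
$1/\omega=2\beta^2$. By $\|t\|$ we denote the distance from $t\in\R$ to
$\Z$, and we put $\kappa=e^{2\pi i\omega}$.
\subsection{The two operators}
Define
\begin{align*}
Hg\,(z)&=g(z+\omega)+g(z-\omega)+2\cos(2\pi z)\,g(z),\\
\tilde Hg\,(z)&=g(z+1)+g(z-1)+2\cos(2\pi z/\omega)\,g(z).
\end{align*}
These operators commute. They act in $\Sw$ and $\Sw'$, are symmetric for
the pairing $\langle\psi,g\rangle=\int_\R\psi g$, and are self-adjoint in
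$L^2(\R)$. The spectrum $\Sigma\subset[-4,4]$ of $H$ coincides with the
spectrum of each of the critical almost Mathieu operators
$$(H_\theta u)_k=u_{k+1}+u_{k-1}+2\cos(2\pi(\theta+k\omega))\,u_k,
\qquad u\in l^2(\Z).$$
The spectrum $\tilde\Sigma$ of $\tilde H$ is the analogous set for the
frequency $\omega_1=\{1/\omega\}$, the fractional part of $1/\omega$. We
put $X=\Sigma\times\tilde\Sigma$.

For $\lambda\in\R$, let
$$e^\pm_\lambda(z)=\exp\big(\pm i\pi(z^2/\omega+\lambda^2)
+2\pi i\lambda z/\alpha\big).$$
\begin{Le}\label{le:chirp}
The formula $f(\lambda)=\langle e^+_\lambda,g\rangle$ defines an
automorphism $g\mapsto f$ of $\Sw$ that is a multiple of a unitary operator
in $L^2(\R)$. One has $\hat f(\lambda)=e^{i\pi/4}\langle e^-_\lambda,g\rangle$.
Moreover, for $\epsilon=\pm$,
\begin{equation}\label{eq:chiral}
He^\epsilon_\lambda=2\cos\big(2\pi\alpha(\lambda+\tfrac\alpha2)\big)
e^\epsilon_{\lambda+\alpha}
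+2\cos\big(2\pi\alpha(\lambda-\tfrac\alpha2)\big)e^\epsilon_{\lambda-\alpha},
\end{equation}
and the same holds with $\tilde H$ and $\beta$ in place of $H$ and $\alpha$.
\end{Le}
\begin{proof}
The map $g\mapsto f$ is a rescaled Fourier transform composed with two
multiplications by imaginary Gaussians. The formula for $\hat f$ follows
from the Fresnel integral
$\int e^{i\pi\lambda^2+2\pi i\lambda t}d\lambda=e^{i\pi/4-i\pi t^2}$ and
the equality $1/\alpha^2=2/\omega$. Next,
$$e^+_\lambda(z\pm\omega)=e^{2\pi i\alpha^2\pm4\pi i\alpha\lambda}\,
e^{\pm2\pi iz}e^+_\lambda(z),\qquad
e^{\pm2\pi iz}e^+_\lambda=e^{-i\pi\alpha^2\mp2\pi i\alpha\lambda}\,
e^+_{\lambda\pm\alpha}.$$
This gives~\eqref{eq:chiral} for $\epsilon=+$. For $\epsilon=-$, one uses
the relation $e^-_\lambda=\overline{e^+_{-\lambda}}$ on $\R$. The
computation for $\tilde H$ is the same.
\end{proof}
Formula~\eqref{eq:chiral} is a form of the chiral gauge for the Harper
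operator, see~\cite{WZ,BJK}.
\subsection{Three-term relations at the nodes}
For $\iota=(\epsilon,\delta)\in\{+,-\}^2$ and $m,n\ge0$, put
$$e^\iota_{mn}=(-1)^{mn+m+n}\,e^\epsilon_{\delta\lambda_{mn}},\qquad
\Phi g=\big(\langle e^\iota_{mn},g\rangle\big)_{\iota,m,n}.$$
Let $s$ be the space of rapidly decreasing double sequences. By
Lemma~\ref{le:chirp}, $\Lambda$ is a free interpolation set if and only if
$\Phi:\Sw\to s^4$ is an isomorphism.

Set $s_m=2\sin(\pi m\omega)$ and $\tilde s_n=2\sin(\pi n/\omega)$. At the
nodes, \eqref{eq:chiral} and its analogue for $\tilde H$ take the form
\begin{equation}\label{eq:three}
He^\iota_{mn}=s_{m+1}e^\iota_{m+1,n}+s_me^\iota_{m-1,n},\qquad
\tilde He^\iota_{mn}=\tilde s_{n+1}e^\iota_{m,n+1}+\tilde s_ne^\iota_{m,n-1}.
\end{equation}
Since $s_0=\tilde s_0=0$, no negative indices occur. This is the reason for
the choice of the set~\eqref{eq:nodes}.

Define polynomials $P_m$ by
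$$s_{m+1}P_{m+1}(E)+s_mP_{m-1}(E)=EP_m(E),\qquad P_0=1,$$
and define $\tilde P_n$ in the same way in terms of $\tilde s_n$.
\begin{Le}\label{le:orth}
The products $P_m(E)\tilde P_n(\tilde E)$ are orthonormal with respect to a
probability measure supported in $X$.
\end{Le}
\begin{proof}
The $P_m$ are orthonormal for a spectral measure of the half-line Jacobi
matrix $J$ with zero diagonal and off-diagonal entries $s_1,s_2,\dots$. By
Lemma~\ref{le:chirp}, $H$ is unitarily equivalent to a direct integral of
Jacobi matrices on the progressions $\lambda+\alpha\Z$. These matrices
depend on $\lambda$ continuously in norm, so the spectrum of each of them
lies in $\Sigma$. For $\lambda=\lambda_{00}$, the matrix has a direct
summand unitarily equivalent to $J$. Thus, the spectrum of $J$ lies in
$\Sigma$. The same argument applies to $\tilde P_n$.
\end{proof}
\subsection{Canonical solutions}
In Section~\ref{sub:poly}, we obtain
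\begin{Th}\label{th:poly}
Under condition~\eqref{eq:cond}, there is a constant $C$ such that
$|P_m|\le C(1+m)^C$ on $\Sigma$ and $|\tilde P_m|\le C(1+m)^C$ on
$\tilde\Sigma$ for all $m\ge0$.
\end{Th}
Related estimates, at the scales preceding a large partial quotient, can be
found in~\cite{LY}.

Assume~\eqref{eq:cond}, and let $(E,\tilde E)\in X$. By
Theorem~\ref{th:poly}, the four series
\begin{equation}\label{eq:canon}
\psi^\iota=\sum_{m,n\ge0}P_m(E)\,\tilde P_n(\tilde E)\,e^\iota_{mn}
\end{equation}
converge in $\Sw'$. By~\eqref{eq:three}, their sums satisfy
\begin{equation}\label{eq:system}
H\psi=E\psi,\qquad \tilde H\psi=\tilde E\psi.
\end{equation}
We call them the {\it canonical solutions}. Similar factorized series are
used for non-real frequencies in~\cite{KS}. In Section~\ref{sub:basis}, we
prove
\begin{Th}\label{th:basis}
Under condition~\eqref{eq:cond}, for every $(E,\tilde E)\in X$, the four
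canonical solutions form a basis in the space of the solutions
$\psi\in\Sw'$ of~\eqref{eq:system}.
\end{Th}

\section{The interpolation theorem}\label{sec:proof}
Here we derive Theorem~\ref{th:main} from Theorems~\ref{th:poly}
and~\ref{th:basis}. First, assuming~\eqref{eq:cond}, we check that the
continuous map $\Phi$ is injective and surjective. It is then an
isomorphism by the open mapping theorem, and~\eqref{eq:formula} is the
preimage of the expansion in unit vectors in $s(\Lambda)^2$. After that, we
show that the conditions on $\omega$ are necessary.
\subsection{Injectivity}
Suppose that $g\in\Sw$, $g\ne0$ and $\Phi g=0$. We use the standard
construction of generalized eigenfunctions. Apply the spectral theorem to
the restrictions of $H$ and $\tilde H$ to the cyclic subspace of $g$. This
gives a finite measure $\mu\ne0$ on $X$ and a contraction
$F:L^2(\R)\to L^2(X,\mu)$ such that $Fg=1$, $FH=EF$ and
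$F\tilde H=\tilde EF$.

Let $h_k$ be the orthonormal Hermite functions. At $\mu$-almost every point
of $X$, one has $\sum(1+k)^{-2}|Fh_k|^2<\infty$, and the formula
$\langle\psi,u\rangle=\sum\langle h_k,u\rangle\,Fh_k(E,\tilde E)$ defines
an element $\psi$ of $\Sw'$. For each $u\in\Sw$, the equality
$\langle\psi,u\rangle=Fu(E,\tilde E)$ holds almost everywhere. Choose a
point where it holds for $g$ and for all $Hh_k$ and $\tilde Hh_k$, and
where $FHh_k=EFh_k$ and $F\tilde Hh_k=\tilde EFh_k$ for all $k$. As the
span of the $h_k$ is dense in $\Sw$, the corresponding $\psi$
solves~\eqref{eq:system}, and $\langle\psi,g\rangle=1$.

By Theorem~\ref{th:basis}, $\psi$ is a combination of the canonical
solutions. All of them vanish on $g$, because $\Phi g=0$. This is a
contradiction.
\subsection{Surjectivity}
Let $\A$ be the set of the functions on $X$ that can be uniformly
approximated by polynomials of degree $d$ with an error $O(d^{-k})$ for
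every $k$. This is an algebra closed under complex conjugation. If
$\varphi\in\A$ is strictly positive, then $1/\varphi\in\A$. Indeed, on a
compact interval in $(0,\infty)$, the function $1/t$ is approximated by
polynomials of degree $d$ with an exponentially small error. Composing them
with real approximants of $\varphi$, one gets approximants of $1/\varphi$
of degree $d^2$ with errors $O(d^{-k})$ for every $k$.

By Theorem~\ref{th:poly}, for $c\in s$, the sum $\sum c_{mn}P_m\tilde P_n$
belongs to $\A$. By Lemma~\ref{le:orth}, this sum determines $c$. The four
sums corresponding to $\Phi g$ are the components of the vector function
$$\Theta g\,(E,\tilde E)=\big(\langle\psi^\iota,g\rangle\big)_\iota.$$
So, it is enough to prove that $\Theta\Sw=\A^4$.
\begin{Le}\label{le:module}
The set $\Theta\Sw$ is an $\A$-submodule of $\A^4$.
\end{Le}
\begin{proof}
Let $Q$ be a polynomial of degree $d\ge1$. The operator $Q(H,\tilde H)$ is a
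linear combination of the pairwise distinct time-frequency shifts
$$g\mapsto e^{2\pi i(k_1+k_2/\omega)z}\,g(z+k_3\omega+k_4),\qquad
k_j\in\Z,\quad |k_j|\le d.$$
Each term of the combination can be extracted by averaging, against a
character, the conjugates of $Q(H,\tilde H)$ by all time-frequency shifts.
So, the coefficients are bounded by the norm of $Q(H,\tilde H)$ in
$L^2(\R)$, and hence by $\max_X|Q|$. It follows that, for a fixed
$g\in\Sw$, each Schwartz seminorm of $Q(H,\tilde H)g$ is at most
$Cd^C\max_X|Q|$, with $C$ independent of $Q$.

Any $\varphi\in\A$ can be written as $\sum Q_j$, where $\deg Q_j\le2^j$ and
$\max_X|Q_j|=O(2^{-jk})$ for every $k$. The series $\sum Q_j(H,\tilde H)g$
then converges in $\Sw$. By~\eqref{eq:system}, $\Theta$ maps its sum to
$\varphi\,\Theta g$.
\end{proof}
The canonical solutions are linearly independent at each point of $X$, and
the functions $\Theta g$ are continuous. By compactness, there are
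$g_1,\dots,g_r\in\Sw$ such that the matrix $G$ with the columns
$\Theta g_j$ has rank four everywhere on $X$. Since $\det GG^*>0$, the
entries of the right inverse $G^*(GG^*)^{-1}$ belong to $\A$. By
Lemma~\ref{le:module}, $\Theta\Sw$ contains the four unit vectors, and so
it equals $\A^4$.
\subsection{Necessity}
The proof consists of four steps.
\par\noindent{\bf 1.} \ Let $\omega=p/q$ be rational. Then
$\Lambda\subset t^{-1}\Z$ with $t^2=8pq$. Take $0\ne g\in\Sw$, and put
$h(x)=(1-e^{2\pi itx})g(x)$ and $f(x)=h(x)-h(x+t)$. As $t^2\in\Z$, the
function $f\ne0$ vanishes on $t^{-1}\Z$. So does
$\hat f(\xi)=(1-e^{2\pi it\xi})\hat h(\xi)$. Thus, \eqref{eq:map} is not
injective.
\par\noindent{\bf 2.} \ From now on, $\omega$ is irrational, and $\Phi$ is
an isomorphism. Then every $\psi\in\Sw'$ has a unique expansion
$\sum c^\iota_{mn}e^\iota_{mn}$ with polynomially bounded coefficients, and
the bound is uniform on equicontinuous sets of distributions.

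For each $E\in\Sigma$, there are $\theta\in[0,1)$ and a solution of
$H_\theta u=Eu$ such that $u_0=1$ and $|u_k|\le1$ for all $k$,
see~\cite[Theorem 3.3]{AJ}. The distributions
$\psi=\sum u_k\delta_{\theta+k\omega}$ form an equicontinuous set and
satisfy $H\psi=E\psi$. By~\eqref{eq:three} and the uniqueness of the
expansion, $c^\iota_{mn}=P_m(E)\,c^\iota_{0n}$.

Fix $g\in C_0^\infty(-\omega,\omega)$ with $g(0)=1$. Then
$\sum c^\iota_{mn}\langle e^\iota_{mn},g(\cdot-\theta)\rangle=1$, and this
series converges uniformly in $E$. Hence, there are $n_0$ and $c>0$
independent of $E$ such that $|c^\iota_{0n}|\ge c$ for some $\iota$ and
some $n\le n_0$. Consequently, $|P_m|\le C(1+m)^C$ on $\Sigma$.
\par\noindent{\bf 3.} \ The polynomial $D=s_1\cdots s_mP_m$ is monic of
degree $m$. So, the $(m,0)$ entry of $D(H_\theta)$ equals one, and
$\max_\Sigma|D|\ge1$. Therefore, the products
$\pi_m=\prod_{j=1}^m(1-\kappa^j)$ satisfy $1/|\pi_m|\le C(1+m)^C$; for the
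size of such products in general, see~\cite{Lu}. We use Euler's formal
identities
$$\sum_{m\ge0}\frac{w^m}{\pi_m}=e^{\ell(w)},\qquad
\sum_{m\ge0}\frac{\kappa^{m(m-1)/2}(-w)^m}{\pi_m}=e^{-\ell(w)},$$
where $\ell(w)=\sum_{j\ge1}\ell_jw^j$ and $\ell_j=1/(j(1-\kappa^j))$. Both
left-hand sides converge in the unit disk, and their product is one. Thus,
$\ell$ is analytic in the disk, and
\begin{equation}\label{eq:ell}
|\re\ell(w)|\le C\ln\frac2{1-|w|}.
\end{equation}
\par\noindent{\bf 4.} \ Let $q_k$ be the denominators of the convergents of
$\omega$. For $k\ge1$, one has $q_{k+2}\ge2q_k$,
$\|q_{k+2}\omega\|\le\frac12\|q_k\omega\|$ and
$\frac12<q_{k+1}\|q_k\omega\|<1$. Let $I$ be the intersection of $[1,n]$
with a residue class modulo $4$. The Riesz product
$$\prod_{k\in I}\big(1+\cos(2\pi q_kx+\arg\ell_{q_k})\big)$$
is a probability density on $[0,1]$. We integrate $\re\ell(re^{2\pi ix})$
against it, with $r=1-1/(2q_n)$. The frequency $q_k$ contributes
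$\frac12r^{q_k}|\ell_{q_k}|\ge a_{k+1}/(8\pi)$.

Any other positive frequency $j$ of the product is a signed sum of the
$q_i$ with a least index $k$ and a greatest index $k+4l$, where $l\ge1$.
Then $j\ge\frac23q_{k+4l}$ and $\|j\omega\|\ge\frac23\|q_k\omega\|$, so
$|\ell_j|\le Cq_{k+1}/q_{k+4l}\le C'4^{-l}$. For given $k$ and $l$, the
moduli of the corresponding Fourier coefficients of the product add up to
at most $2^l$. So, these frequencies contribute $O(n)$ in total.
Using~\eqref{eq:ell} and summing over the four residue classes, we get
$$\sum_{k=1}^na_{k+1}\le C(\ln q_n+n)\le C\sum_{k=1}^n\ln(1+a_k)+Cn
\le\frac12\sum_{k=1}^na_k+C'n.$$
This gives~\eqref{eq:cond}.

\section{Monodromization with uniform estimates}\label{sec:mono}
In this section, we introduce a class of matrices and show that a matrix of
this class with a slowly growing cocycle is conjugate to one of bounded
norm. Then we construct minimal solutions and estimate them. We write
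$z=x+iy$, $w=e^{2\pi iz}$ and $\zeta=e^{2\pi iz/\omega}$. For a matrix,
$|\cdot|$ is the Hilbert--Schmidt norm, and ${}^t$ is the transposition. An
entire function is called {\it real} if it is real on $\R$.
\subsection{A class of matrices}
Let $\M$ consist of the $2\times2$ matrix functions
$$M(z)=A\,w^{-1}+B+\bar A\,w,\qquad B\ \text{real},\quad\det M\equiv1,\quad
|\tr A|=1.$$
Note that $A$ has rank one. Put $\|M\|^2=\int_0^1|M(x)|^2dx$. The class
contains the Harper matrices
$$M^E(z)=\begin{pmatrix}E-2\cos2\pi z&-1\\1&0\end{pmatrix},\qquad E\in\R,$$
and $\|M^E\|\le5$ for $|E|\le4$. For a frequency $\theta\in\R$, let
$$M_k(x)=M(x+(k-1)\theta)\cdots M(x),\qquad
\Gamma(N;\theta,M)=\max_{0\le k\le N}\ \max_{x\in\R}|M_k(x)|.$$
We call the pair $(\theta,M)$ {\it subexponential} if
$\ln\Gamma(N;\theta,M)=o(N)$.
\begin{Le}\label{le:normal}
There is an absolute constant $R\ge5$ with the following property. If
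$M\in\M$ and $(\theta,M)$ is subexponential, then there is a real
unimodular matrix function $G$, constant or of the form
$G_0e^{i\pi z}+\bar G_0e^{-i\pi z}$, such that $G(z+\theta)^{-1}M(z)G(z)$
belongs to $\M$ and has norm at most $R$.
\end{Le}
\begin{proof}
{\bf 1.} \ We first arrange that $0\le\det B\le2$. Write $A=v\ell$ with a
column $v$ and a row $\ell$. The constant term of the identity $\det M=1$
gives $\det B=\tr A\bar A=|\ell\bar v|^2\ge0$. Suppose that $\det B>2$. As
$|\ell v|=1$, the vectors $v$ and $\bar v$ form a basis. In this basis,
$$M=\begin{pmatrix}a+\tau/w&b+c/w\\
\bar b+\bar cw&\bar a+\bar\tau w\end{pmatrix},\qquad
|\tau|=1,\quad|c|^2=\det B,$$
and $\det M=1$ implies $|a|=|b||c|$ and $|a|^2=|b|^2+|c|^2$. Take
$G=\diag(e^{-i\pi z},e^{i\pi z})$; in the original basis, this matrix is
real. Then $G(z+\theta)^{-1}M(z)G(z)$ has the first row
$e^{i\pi\theta}(a+\tau/w,\ c+bw)$ and belongs to $\M$. The determinant of
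its constant term equals $|a|^2-|c|^2=|c|^2/(|c|^2-1)<2$.
\par\noindent{\bf 2.} \ Now we show that a constant conjugation suffices.
Otherwise, there are subexponential pairs $(\theta_j,M^{(j)})$ with
$0\le\det B^{(j)}\le2$ such that $\|M^{(j)}\|\to\infty$ and $\|M^{(j)}\|$
is within the factor $1+1/j$ of the infimum over the
${\rm SL}(2,\R)$-conjugacy class. We may assume that
$$M^{(j)}/\|M^{(j)}\|\to Z=Z_1w^{-1}+Z_0+\bar Z_1w.$$
Then $Z$ has the least norm in its conjugacy class, $\det Z\equiv0$,
$\det Z_0=0$ and $\tr Z_1=0$. The two conditions on determinants imply that
$\det$ vanishes on the span of $Z_0$, $Z_1$ and $\bar Z_1$. The elements of
a linear space of singular real $2\times2$ matrices have a common null
vector or take values in a common line. So, in a suitable orthonormal
basis, $Z$ is triangular, and one of its diagonal entries is zero. By
minimality, the off-diagonal entry is zero too. As $\tr Z$ is constant,
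$\pm Z$ is a constant orthogonal projector of rank one. Thus, for large
$j$, all the matrices $M^{(j)}(x)$ preserve a fixed cone around its range
and at least double the length of the vectors in this cone. This
contradicts the subexponential growth.
\end{proof}
We fix $R$. Until the end of the section, $C$ and $Y$ denote absolute
constants.
\subsection{Solutions near $+i\infty$}
The next lemma is a standard diagonalization, compare~\cite[Section 4.4]{FS}.
\begin{Le}\label{le:diag}
Let $M\in\M$, $\|M\|\le R$ and $\theta\in\R$. In a half-plane $y\ge Y\ge1$,
there are analytic $1$-periodic functions $V$ and $\gamma$ such that
$\det V=1$, $|V|\le C$, $|\gamma|\le C|w|$ and
$$M(z)V(z)=V(z+\theta)\diag(\rho(z),1/\rho(z)),\qquad
\rho=(\tr A)\,w^{-1}e^\gamma.$$
If $M=M^E$, then $V=I+O(w)$.
\end{Le}
\begin{proof}
The eigenvalues of $A$ are $\tau=\tr A$ and $0$. After a bounded unimodular
conjugation, which is not needed for $M^E$, one has
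$wM=\diag(\tau,0)+(m_{ij}(w))$ with $m_{ij}=O(w)$. Let $q=e^{2\pi i\theta}$.
The directions of the vectors $(1,u(w))^t$ and $(v(w),1)^t$ are invariant if
$$u(qw)=\frac{m_{21}+m_{22}u(w)}{\tau+m_{11}+m_{12}u(w)},\qquad
v(w)=\frac{m_{22}v(qw)-m_{12}}{\tau+m_{11}-m_{21}v(qw)}.$$
On a disk of a sufficiently small absolute radius, these are fixed point
equations for contractions of the unit ball of $H^\infty$. Their solutions
are $O(w)$. Take $(1,u)^t$ and $(v,1)^t/(1-uv)$ for the columns of $V$.
\end{proof}
Now let $\theta=\omega$, and write $\gamma=\sum_{j\ge1}\gamma_jw^j$, so that
$|\gamma_j|\le Ce^{2\pi jY}$. Let $j'$ be the integer nearest to $j\omega$.
Put
$$\eta(z)=\sum_{j\ge1}\gamma_j\,\frac{w^j-\zeta^{j'}}{\kappa^j-1},$$
where the term $\zeta^{j'}$ is omitted if $j'=0$. One has
$|\kappa^j-1|\ge4|j\omega-j'|$, and $j'/\omega\ge2j/3$ if $j'\ne0$. So, each
fraction is bounded by $C(1+|z|)\,\omega^{-1}e^{-4\pi jy/3}$. Therefore,
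\begin{equation}\label{eq:eta}
\eta(z+\omega)-\eta(z)=\gamma(z),\qquad
|\eta(z)|\le C(1+|x|)\,\omega^{-1}e^{-y},\qquad y\ge2Y.
\end{equation}
With $\vartheta=\pi\omega+\arg\tr A$, $|\vartheta|\le2\pi$, define
\begin{equation}\label{eq:U}
U=V\diag(e^\phi,e^{-\phi}),\qquad
\phi(z)=-i\pi z^2/\omega+i\vartheta z/\omega+\eta(z).
\end{equation}
Then $\det U=1$, $U(z+\omega)=M(z)U(z)$ and
\begin{equation}\label{eq:r}
U(z+1)=U(z)\diag(r,1/r),\qquad r=r_0\zeta^{-1}+O(1),\quad|r_0|=1,
\end{equation}
where $r$ is $\omega$-periodic and the asymptotics refers to $y\to+\infty$.
\subsection{Minimal solutions}
We look for entire matrix solutions of the pair of equations
\begin{equation}\label{eq:pair}
\Psi(z+\omega)=\pm M(z)\Psi(z),\qquad
\Psi(z+1)=\Psi(z)\,\tilde M^t(z/\omega).
\end{equation}
Here the sign is independent of $z$, and $\tilde M$ is the {\it monodromy
matrix} of $\Psi$.
\begin{Def}
A real entire solution of the first equation in~\eqref{eq:pair} is
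{\it of order $d$} if $U^{-1}\Psi=O(|\zeta|^{-d})$ as $y\to+\infty$.
\end{Def}
The following statement is a version of a result of~\cite{BF}. We include a
proof since we need it for all the matrices of our class.
\begin{Pro}\label{pro:exist}
Let $M\in\M$ and $\|M\|\le R$. There are $\tilde M\in\M$ and a real entire
solution $\Psi$ of~\eqref{eq:pair} of order $1/2$ with $\det\Psi=\pm1$.
\end{Pro}
\begin{proof}
The vector solutions of $\sigma(z+\omega)=M(z)\sigma(z)$ are the sections of
a holomorphic bundle of rank two over the punctured $\zeta$-plane. Extend
it to $\zeta=0$ and $\zeta=\infty$ by taking the columns of $U(z)$ and of
$\overline{U(\bar z)}$ as frames. The extended bundle has trivial
determinant. By the Birkhoff--Grothendieck theorem, it is isomorphic to
$\mathcal O(k)\oplus\mathcal O(-k)$ with some $k\ge0$.
\par\noindent{\bf 1.} \ Let $k=0$. The global sections form a
two-dimensional space invariant under $\sigma(z)\mapsto\overline{\sigma(\bar z)}$.
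A real basis of this space gives a solution $\Psi$ with a constant nonzero
determinant, which we normalize. The matrix $G(\zeta)=U^{-1}\Psi$ is
analytic and invertible at $\zeta=0$. The function
$$\Psi(z)^{-1}\Psi(z+1)=G(\zeta)^{-1}\diag(r,1/r)\,G(e^{2\pi i/\omega}\zeta)$$
is real, entire, $\omega$-periodic and unimodular. At $\zeta=0$, it has a
simple pole, and the trace of the residue is $r_0$. Hence, $\tilde M\in\M$.
\par\noindent{\bf 2.} \ Let $k\ge1$. Here we argue as
in~\cite[Theorem 2.4]{FS}. There is a nonzero section vanishing at
$\zeta=0$. Multiply it by $e^{-i\pi z/\omega}$, and take the real or the
imaginary part on $\R$. This gives a real entire solution $\sigma\ne0$ of
$\sigma(z+\omega)=-M(z)\sigma(z)$ such that $\sigma=U\,(a,b)^t$, where
$\zeta^{-1/2}a$ and $\zeta^{-1/2}b$ are analytic at $\zeta=0$. The Wronskian
$$W=\det(\sigma(z+1),\sigma(z))=r\,a(z+1)\,b(z)-r^{-1}a(z)\,b(z+1)$$
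is real, entire, $\omega$-periodic and bounded. So, it is constant.

Suppose that $W=0$. Unless $ab\equiv0$, the two terms in $W$ have different
orders at $\zeta=0$. So, $a\equiv0$ or $b\equiv0$, and
$\sigma(z+1)=h\,\sigma(z)$, where $h$ is a rational function of $\zeta$
with a zero or a pole at $\zeta=0$. As $h$ is real for real $z$, it has
either zeros at both $0$ and $\infty$, or poles at both. In the punctured
plane, its divisor is the difference of the zero divisors of $\sigma(z+1)$
and $\sigma(z)$, and so has degree zero. This is impossible.

Thus, $W\ne0$, and we normalize $\sigma$ so that $W=\pm1$. In particular,
$\zeta^{-1/2}a$ does not vanish at $\zeta=0$. Since $W$ is constant,
$\sigma(z+1)+\sigma(z-1)=v(z)\sigma(z)$ with a real entire
$\omega$-periodic $v$. The first component of this equality in the frame
$U$ gives $v=r_0e^{i\pi/\omega}\zeta^{-1}+O(1)$. It remains to put
\[\Psi(z)=(\sigma(z),\sigma(z-1)),\qquad
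\tilde M(z)=\begin{pmatrix}v(\omega z)&-1\\1&0\end{pmatrix}.\qedhere\]
\end{proof}
\subsection{An estimate for the minimal solutions}
In this subsection, $M,\tilde M\in\M$ have norms at most $R$. We denote by
$\tilde V$, $\tilde\gamma$ and $\tilde\rho$ the functions given by
Lemma~\ref{le:diag} for $\tilde M$ and $\theta=1/\omega$.
\begin{Le}\label{le:off}
If $\Psi$ is an entire solution of~\eqref{eq:pair}, then the matrix
$\Xi$ defined for $y\ge Y$ by $\Psi(z)=V(z)\,\Xi(z)\,\tilde V^t(z/\omega)$
is diagonal.
\end{Le}
\begin{proof}
Equations~\eqref{eq:pair} become
\begin{equation}\label{eq:Xi}
\Xi(z+\omega)=\pm\diag(\rho,1/\rho)\,\Xi(z),\qquad
\Xi(z+1)=\Xi(z)\diag(\tilde\rho,1/\tilde\rho),
\end{equation}
where $\rho=\rho(z)$ and $\tilde\rho=\tilde\rho(z/\omega)$. On a high
horizontal line, $|\rho|,|\tilde\rho|\ge2$. So, each of the shifts by
$\omega$ and by $-1$ at least doubles $|\Xi_{12}|$, and
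$|\Xi_{12}(z+\{k\omega\})|\ge2^k|\Xi_{12}(z)|$ for all $k\ge1$. The
left-hand side is bounded in $k$. Hence, $\Xi_{12}=0$. For $\Xi_{21}$, one
uses the opposite shifts.
\end{proof}
\begin{Pro}\label{pro:bound}
If $\Psi$ is a real entire solution of~\eqref{eq:pair} of order one with
$\det\Psi=\pm1$, then $|\Psi(x)|\le e^{C/\omega}$ for $0\le x\le1$.
\end{Pro}
\begin{proof}
By Lemma~\ref{le:off}, $\Psi=U\diag(p,\pm1/p)\,\tilde V^t(z/\omega)$ for
$y\ge2Y$. Here $p(z+\omega)=\pm p(z)$, and both $p$ and $1/p$ are
$O(|\zeta|^{-1})$. Therefore,
$$\ln|p|=c+\nu\ln|\zeta|+h,\qquad|\nu|\le1,$$
where $c\in\R$, and $h$ is a harmonic function of $\zeta$ vanishing at
$\zeta=0$. We have to estimate $c$ and $h$.

As $V^{\pm1}$ and $\tilde V^{\pm1}$ are bounded, $\ln|\Psi|$ differs from
$\big|\re\phi+\ln|p|\big|$ by at most $C$. Let $y_0\ge2Y$, and put
$x_*=-c\,\omega/(4\pi y_0)$. We use~\eqref{eq:eta}, \eqref{eq:U} and the
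inequality $|x|\le|x-x_*|+|x_*|$. They allow us to fix an absolute constant
$y_0$ so that, on the lines $y=y_0$ and $y=2y_0$,
\begin{equation}\label{eq:lines}
\Big|\,\ln|\Psi|-|c+h+2\pi xy/\omega|\,\Big|\le
\frac{C(1+|x-x_*|)}\omega+\frac{|c|}{100}.
\end{equation}
Let $S$ be the maximum of $|c/2+h|$ on the line $y=y_0$. On this line, $h$
has zero mean, so $|c|\le2S$ and $|h|\le2S$. By the Schwarz lemma for
harmonic functions, $|h|\le\frac8\pi e^{-2\pi y_0/\omega}S\le S/10$ on the
line $y=2y_0$. On the latter line, $c+2\pi xy/\omega=4\pi y_0(x-x_*)/\omega$.
Since $\Psi$ is real, \eqref{eq:lines} gives
\begin{equation}\label{eq:strip}
\ln|\Psi|\le S/4+C(1+|x-x_*|)/\omega
\end{equation}
for $y=\pm2y_0$. By~\eqref{eq:pair}, the subharmonic function $\ln|\Psi|$
grows at most linearly in the strip $|y|\le2y_0$. So, it does not exceed
the Poisson integral of its boundary values, and~\eqref{eq:strip} holds in
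the whole strip with a larger $C$.

Choose a point with $y=y_0$ and $|x-x_*|\le\omega$ where $|c/2+h|=S$. At
this point, $c+2\pi xy/\omega$ differs from $c/2$ by at most $2\pi y_0$.
Comparing~\eqref{eq:lines} with~\eqref{eq:strip}, we get
$S-S/50\le S/4+C/\omega$. Hence, $S\le C/\omega$ and $|x_*|\le C$. Now the
statement follows from~\eqref{eq:strip}.
\end{proof}
\subsection{Growth of the cocycles}
\begin{Th}\label{th:cocycle}
Let $M\in\M$, $\|M\|\le R$, and let $(\omega,M)$ be subexponential. Then,
for $N\ge2$ and $n=2\lceil\log_2N\rceil$,
$$\ln\Gamma(N;\omega,M)\le C\,(a_1+\dots+a_n).$$
\end{Th}
\begin{proof}
Take $\Psi$ and $\tilde M$ from Proposition~\ref{pro:exist}. By the first
equation in~\eqref{eq:pair}, $\ln|\Psi(x)|=o(x)$ as $x\to+\infty$. By the
second one, $(1/\omega,\tilde M)$ is subexponential. Apply
Lemma~\ref{le:normal} to this pair. Replace $\tilde M$ by the conjugate
matrix and $\Psi(z)$ by $\Psi(z)\,G^t(z/\omega)^{-1}$. This
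preserves~\eqref{eq:pair}, up to the choice of the sign. Now
$\|\tilde M\|\le R$, and $\Psi$ is of order one, so
Proposition~\ref{pro:bound} applies.

Let $0\le x<1$ and $k\ge0$. Write $x+k\omega=l+x'$ with $l\in\Z$ and
$0\le x'<1$. Equations~\eqref{eq:pair} give the renormalization formula,
compare~\cite[Theorem 3.1]{FS},
$$M_k(x)=\pm\Psi(x')\,\tilde M_l^t(x'/\omega)\,\Psi(x)^{-1},$$
where $\tilde M_l$ is the product for the frequency $1/\omega$, or,
equivalently, $\omega_1$. Thus,
$$\Gamma(N;\omega,M)\le e^{C/\omega}\,\Gamma(\omega N+1;\omega_1,\tilde M).$$
The pair $(\omega_1,\tilde M)$ satisfies the hypotheses of the theorem, so
the inequality can be iterated. Put $\omega_0=\omega$,
$\omega_{j+1}=\{1/\omega_j\}$, $N_0=N$ and $N_{j+1}=\omega_jN_j+1$. As
$\omega_j\omega_{j+1}<1/2$, one has $N_{j+2}\le N_j/2+2$, and so $N_n\le5$.
It remains to note that $1/\omega_j\le2a_{j+1}$.
\end{proof}

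\section{Properties of the canonical solutions}\label{sec:last}
Here we prove Theorems~\ref{th:poly} and~\ref{th:basis}. We
assume~\eqref{eq:cond}, and the constants may depend on $\omega$. The
frequency $\omega_1$ satisfies~\eqref{eq:cond} too. Since $a_k=O(k)$, one has
\begin{equation}\label{eq:dioph}
\|j\omega\|\ge c/j^2,\qquad\|j/\omega\|\ge c/j^2,\qquad j\ge1,
\end{equation}
with some $c>0$.
\subsection{Proof of Theorem~\ref{th:poly}}\label{sub:poly}
Up to signs, the $\tilde P_m$ are the polynomials $P_m$ for the frequency
$\omega_1$. So, we treat $P_m$ only. Let $E\in\Sigma$.
\par\noindent{\bf 1.} \ For every irrational frequency, the Lyapunov
exponent of the critical almost Mathieu operator vanishes on the
spectrum~\cite{BJ}. For a continuous cocycle over an irrational rotation,
this exponent equals $\lim k^{-1}\ln\max_x|M_k(x)|$, see~\cite{Fu}. Thus,
$(\omega,M^E)$ is subexponential. By Theorem~\ref{th:cocycle}
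and~\eqref{eq:cond},
\begin{equation}\label{eq:power}
\Gamma(N;\omega,M^E)\le CN^C,\qquad N\ge1,
\end{equation}
uniformly in $E\in\Sigma$.
\par\noindent{\bf 2.} \ Put $f_m=(-i)^me^{i\pi\omega m(m+1)/2}P_m(E)$. The
recurrence for $P_m$ turns into
$$(1-\kappa^{-m-1})f_{m+1}+(1-\kappa^m)f_{m-1}=Ef_m.$$
Consider the formal series $F=\sum f_mw^m$ and $\bar F=\sum\bar f_mw^m$. The
last recurrence and its complex conjugate mean that the formal Laurent
series
$$y_k^+=(-w)^k\kappa^{k(k+1)/2}F(\kappa^kw),\qquad
y_k^-=(-w)^{-k}\kappa^{-k(k-1)/2}\bar F(\kappa^kw)$$
solve the equation
$$y_{k+1}+y_{k-1}+(\kappa^kw+\kappa^{-k}w^{-1})\,y_k=Ey_k,\qquad k\in\Z.$$
Their Wronskian $W(w)=y^-_{k+1}y^+_k-y^+_{k+1}y^-_k$ is independent of $k$.
Comparing $k=0$ and $k=1$, we get $W(w)=\kappa W(\kappa w)$. So, $W$ reduces
to its leading term $-1/w$. It follows that
$$D_k=-w\,(y_k^-y_0^+-y_k^+y_0^-)$$
is the solution with $D_0=0$ and $D_1=1$. For $k\ge1$, it is a Laurent
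polynomial equal, up to the sign, to an entry of $M^E_k$.
\par\noindent{\bf 3.} \ Let $k>m\ge1$. Up to a factor of modulus one, the
coefficient of $w^{m+1-k}$ in $D_k$ equals
$$b_k=\sum_{j=0}^m\bar f_jf_{m-j}\,\kappa^{jk}.$$
Hence, $|b_k|\le\Gamma(k;\omega,M^E)$. Let the maximum $\mu$ of
$|f_jf_{m-j}|$ be attained at $j=j_0$. As $f_0=1$, one has
$\mu\ge|P_m(E)|$. By~\eqref{eq:dioph}, the mean of $b_k\kappa^{-j_0k}$ over
$m<k\le m+L$ has modulus at least $\mu(1-Cm^3/L)$. Taking $L$ of order
$m^3$, we obtain $|P_m(E)|\le2\,\Gamma(Cm^3;\omega,M^E)$. Together
with~\eqref{eq:power}, this proves the theorem.
\subsection{Absence of entire common solutions}
On the imaginary axis, $H$ turns into the positive operator known as the
quantized mirror curve of local $\mathbb P^1\times\mathbb P^1$,
see~\cite{HKT,KS}. Its spectrum lies to the right of $[-4,4]$, and this
leads to
\begin{Pro}\label{pro:entire}
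If $E,\tilde E\in[-4,4]$, then~\eqref{eq:system} has no nonzero entire
solution.
\end{Pro}
\begin{proof}
Let $\psi$ be an entire solution. The matrix
$$\Psi(z)=\begin{pmatrix}\psi(z)&\psi(z-1)\\
\psi(z-\omega)&\psi(z-1-\omega)\end{pmatrix}$$
solves~\eqref{eq:pair} with the plus sign, $M=M^E$ and
$\tilde M=M^{\tilde E}$. By Lemma~\ref{le:off},
$$\psi=V_{11}\tilde V_{11}\,\Xi_{11}+V_{12}\tilde V_{12}\,\Xi_{22},\qquad
V_{12}\tilde V_{12}=O(w\zeta),$$
where $\tilde V$ is taken at $z/\omega$.

For large $y$, \eqref{eq:dioph} allows us to solve, by Fourier series, the
equations $b(z+\omega)-b(z)=\gamma(z)$ and
$\tilde b(z+1)-\tilde b(z)=\tilde\gamma(z/\omega)$ in bounded analytic
functions of periods $1$ and $\omega$, respectively. Put
$$\chi(z)=\exp\big(-i\pi z^2/\omega+i\pi(1+1/\omega)z+b(z)+\tilde b(z)\big).$$
As $\tr A=-1$ for the Harper matrices, $\chi(z+\omega)=\rho(z)\chi(z)$ and
$\chi(z+1)=\tilde\rho(z/\omega)\chi(z)$. By~\eqref{eq:Xi}, the functions
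$\Xi_{11}/\chi$ and $\Xi_{22}\,\chi$ have the periods $1$ and $\omega$, and
so are constant. The same reasoning applies to $\overline{\psi(\bar z)}$.
We conclude that
$$|\psi(x+iy)|\le C\,e^{-\pi(1+\omega-2|x|)\,|y|/\omega},\qquad|x|\le\omega.$$
Since $\omega<1$, this estimate justifies the shifts of contours below.

Let $\psi^*(z)=\overline{\psi(-\bar z)}$ and
$I(x)=\int_\R|\psi(x+iy)|^2dy$. Multiply the equation $H\psi=E\psi$ by
$\psi^*$, and integrate along the imaginary axis. In the terms containing
$\psi(z\pm\omega)$, move the contour to $x=\mp\omega/2$. This gives
$$E\,I(0)=I(\omega/2)+I(-\omega/2)+\int_\R2\cosh(2\pi y)\,|\psi(iy)|^2dy.$$
Moving the contour in the integral of $\psi\psi^*$ to $x=\omega/2$, we also
get $2I(0)\le I(\omega/2)+I(-\omega/2)$. If $\psi\ne0$, these two relations
imply $E>4$.
\end{proof}
\subsection{Proof of Theorem~\ref{th:basis}}\label{sub:basis}
We show that the canonical solutions are independent, and then that the
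space of solutions has dimension at most four.
\par\noindent{\bf 1.} \ For $\iota=(\epsilon,\delta)$, the
series~\eqref{eq:canon} converges in the half-plane $\delta y>0$. Its sum
is an analytic solution of~\eqref{eq:system}, and $\psi^\iota$ is its
boundary value in the sense of distributions. Suppose that
$\sum c_\iota\psi^\iota=0$. Then the analytic functions
$$c_{++}\psi^{++}+c_{-+}\psi^{-+},\quad y>0,\qquad\text{and}\qquad
-c_{+-}\psi^{+-}-c_{--}\psi^{--},\quad y<0,$$
have the same boundary value. By the edge-of-the-wedge theorem, they are
restrictions of one entire function. By Proposition~\ref{pro:entire}, this
function is zero. As $\delta y\to+\infty$, one has
$\psi^\iota=e^\iota_{00}\,(1+o(1))$, and
$|e^{+\delta}_{00}/e^{-\delta}_{00}|=e^{-4\pi xy/\omega}$. Taking $x=\pm1$,
we see that all the $c_\iota$ vanish.
\par\noindent{\bf 2.} \ Let $\Psi$ and $\tilde M$ be given by
Proposition~\ref{pro:exist} for $M=M^E$. If $\psi\in\Sw'$ and
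$H\psi=E\psi$, then
$$(\psi(x),\psi(x-\omega))^t=\Psi(x)\,p(x),\qquad
p=\sum_jp_j\zeta^j,\quad p_j\in\C^2.$$
Here $p$ is a periodic or antiperiodic distribution, and $j$ runs over $\Z$
or over $\Z+\frac12$, according to the sign in~\eqref{eq:pair}. The
equation $\tilde H\psi=\tilde E\psi$ takes the form $Lp=0$, where
$$L=T+T^{-1}+\zeta+\zeta^{-1}-\tilde E,\qquad
Tp\,(x)=\tilde M^t(x/\omega)\,p(x+1).$$
Write $\tilde M^t(x/\omega)=K\zeta^{-1}+K_0+\bar K\zeta$. The inverse of
this matrix is its adjugate. So, for $v\in\C^2$,
$$L(\zeta^jv)=\zeta^{j-1}L_j^-v+\zeta^jL_j^0v+\zeta^{j+1}L_j^+v,$$
where
$$L_j^-=I+e^{2\pi ij/\omega}K+e^{2\pi i(1-j)/\omega}\operatorname{adj}K,\qquad
L_j^+=\overline{L^-_{-j}}.$$
The eigenvalues of $K$ are $\tau=\tr K\ne0$ and $0$. Therefore,
$$\det L_j^-=\big(1+\tau e^{2\pi ij/\omega}\big)
\big(1+\tau e^{2\pi i(1-j)/\omega}\big).$$
As $\omega$ is irrational, there is an integer $k\ge1$ such that the
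$L_j^\pm$ are invertible for $|j|>k$. Hence, a solution of $Lp=0$ is
determined by its coefficients with $|j|\le k+1$.
\par\noindent{\bf 3.} \ Let $\mathcal P_k$ be the space of the sums
$\sum_{|j|\le k}p_j\zeta^j$. If $p\in\mathcal P_k$ and $Lp=0$, then the
first component of $\Psi p$ is an entire solution of~\eqref{eq:system}, and
$p=0$ by Proposition~\ref{pro:entire}. Thus, $L\mathcal P_k$ has
codimension four in $\mathcal P_{k+1}$.

For a trigonometric polynomial $p'$, let
$[p,p']=\sum_j\det(p_j,p'_{-j})$ be the mean value of $\det(p,p')$. This
form is non-degenerate on $\mathcal P_{k+1}$. As $\det\tilde M=1$, one has
$[Tp,Tp']=[p,p']$, and so $[Lp,p']=[p,Lp']$. If $Lp=0$, then the part of
$p$ with $|j|\le k+1$ annihilates $L\mathcal P_k$, and so lies in a fixed
four-dimensional space. By the second step, the solutions
of~\eqref{eq:system} form a space of dimension at most four. This finishes
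the proof of Theorem~\ref{th:basis}, and with it the proof of
Theorem~\ref{th:main}.

\end{document}
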